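\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lem}[mainthm]{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[prop]{Definition}

\newcommand{\rr}{\mathbb R}
\newcommand{\zz}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\mathcal G}
\newcommand{\tw}{\mathsf t}
\newcommand{\pe}{\mathrel{{+}{=}}}
\newcommand{\me}{\mathrel{{-}{=}}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\dv}{div}

\title{Open sets of diffeomorphisms\\ with Lyapunov unstable Milnor attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On every closed manifold of dimension at least $250$, and for $12\le r\le\infty$, we construct a nonempty open set of $C^r$-diffeomorphisms each of which has a Lyapunov unstable Milnor attractor. This answers a question of Yu.~Ilyashenko. I.~Shilin had obtained instability for residual subsets of open sets. Every diffeomorphism in our open set has infinitely many sinks, so the conjecture of J.~Palis on the density of finitude of attractors fails in these dimensions and smoothness classes. The proof produces a renormalization that can be iterated indefinitely on an open set of maps.
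\end{abstract}

\section{Introduction}

An attractor should describe where typical orbits go. One would also like the orbits that start near it to remain near it. For the measure-theoretic notion of attractor, this second property can fail. Throughout, $M$ is a closed Riemannian manifold with its volume.

\begin{defin}[\cite{M}]
The \emph{Milnor attractor} $A_M(F)$ of a diffeomorphism $F$ is the least closed set that contains $\omega(x)$ for almost every $x\in M$.
\end{defin}

\begin{defin}
An invariant set is \emph{Lyapunov stable} if each of its neighborhoods contains the forward orbit of some smaller neighborhood.
\end{defin}

Ilyashenko asked whether the Milnor attractor can be unstable for all maps in an open set of diffeomorphisms; see \cite{IS,O}. On manifolds with boundary this happens in the example of I.~Kan \cite{K}, which relies on the invariance of the boundary. For closed manifolds, Shilin \cite{Sh} proved that instability is Baire-generic in every open set with a persistent homoclinic tangency of a sectionally dissipative saddle. His argument leaves an exceptional set that may be dense, and he records the question as open. We show that the answer is positive.

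\begin{mainthm}\label{thm:main}
Let $\dim M\ge250$ and $12\le r\le\infty$. There is a nonempty open set $\mathcal U\subset\Diff^r(M)$ such that every $F\in\mathcal U$ has a Lyapunov unstable Milnor attractor and infinitely many hyperbolic periodic sinks.
\end{mainthm}

The conclusion about sinks also goes beyond the earlier results. S.~Newhouse \cite{N} found infinitely many sinks for locally generic maps. P.~Berger \cite{B} found them for all parameter values in locally generic families of finite smoothness. D.~Mints and D.~Turaev \cite{MT} obtained them for an open set of parameters in a dense set of smooth families in the sectionally dissipative Newhouse domain. M.~Benedicks, M.~Martens and L.~Palmisano \cite{BMP} showed that they can persist along laminations of codimension two. None of these results gives an open set of maps.

Our construction uses no Baire argument. We build a piecewise polynomial map that runs a program stored in the coordinates of a point. The program simulates the map itself on a smaller scale, in such a way that the effects of a perturbation cancel to first order. Only the error in the Jacobian survives. We compensate for it by choosing the program.

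Several ideas are borrowed. The encoding of stacks by affine maps is that of C.~Moore \cite{Mo}. Self-simulation with error correction comes from cellular automata and tilings \cite{G,DRS}. Cancelling systematic errors by averaging along closed words is the method of dynamical decoupling in quantum control \cite{VK,KLV}. Reading a whole table in order to hide which entry is needed is the simplest form of oblivious memory access \cite{GO}. The control of the Jacobian imitates the covering property of blenders \cite{BD}.

We have not optimized the numbers $250$ and $12$. The method says nothing about low dimensions, low smoothness or an arbitrary Newhouse domain, all of which are covered by the generic result of \cite{Sh}. As in that paper, we use only that the attractor is closed, contains all sinks and consists of non-wandering points. So Theorem~\ref{thm:main} holds for statistical and minimal attractors too.

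\section{Preliminaries}

We will find a $C^{12}$-open set that contains a $C^\infty$ map, and this settles all $r\ge12$. So we fix
\[
d=\dim M\ge250,\qquad r=12,\qquad D=24,\qquad D'=75 .
\]
The notation $x_i\pe f$ stands for the map that adds $f$ to the coordinate $x_i$ and keeps the others; $x_i\me f$ is its inverse. For a vector field $\phi$ we put $g^*\phi=(Dg)^{-1}\,\phi\circ g$. The Euler field is $E=\sum x_i\partial_i$.

Let $V_k$ be the space of divergence-free polynomial vector fields on $\rr^d$ of degree at most $k$, and let $V=V_{4D+3}$. A positive diagonal matrix $\tau$ acts on $x^\beta\partial_i$ by the factor $\chi(\tau)=\tau^\beta/\tau_i$. We call $\chi=\beta-\mathbf e_i$ the \emph{weight} of this field. Thus $V=\bigoplus V^\chi$, with projections $\pi_\chi$, and $V^0$ consists of the traceless diagonal linear fields.

Choose a diagonal matrix $\tau_0$ whose entries are powers of $2$ and for which the numbers $\chi(\tau_0)$ are pairwise distinct. Choose $m$ so that $10d$ and all differences of these numbers are units of the ring $R=\zz[1/m]$. Let $\Gamma$ be the group of matrices in $GL_d(R)$ with positive determinant. Since $R$ is Euclidean, $\Gamma$ is generated by its positive diagonal matrices and the shears $g_{ij}\colon x_i\pe x_j$. Let $\G$ be the group generated by $\Gamma$ and the maps
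\[
\theta\colon x_1\pe1,\qquad Q\colon x_1\pe x_2x_3 .
\]
Its elements are polynomial automorphisms with constant positive Jacobian. We write $\iota$ for the map that changes the signs of $x_1$ and $x_2$.

\begin{defin}
A \emph{machine} is a finite directed graph in which each edge $e$ carries a closed box $K_e\subset K=[-1,1]^d$ and a map $g_e\in\G$. Edges with a common origin must have disjoint boxes. Edges with a common end must have disjoint images $g_e(K_e)$.

A \emph{perturbation} is a family $\phi$ of $C^r$ vector fields $\phi_e$ on $K_e$. It replaces $g_e$ by $f_e=g_e\circ(\id+\phi_e)$. We put $\|\phi\|=\max\|\phi_e\|_{C^r}$. The \emph{count} of a path is the formal sum of its edges.
\end{defin}

Suppose that maps $g_1,\dots,g_\ell$ are applied in this order and are perturbed by fields $\phi_1,\dots,\phi_\ell$. To first order, their composition is then perturbed by
\begin{equation}\label{eq:error}
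\sum_j(g_{j-1}\circ\dots\circ g_1)^*\phi_j .
\end{equation}
We call this field the \emph{error} of the sequence, and the composition its \emph{value}.

The construction depends on a large integer $n$. Put $\Lambda=2^{2^n}$. A quantity is \emph{bounded} if it has a bound independent of $n$, and \emph{moderate} if it is at most a fixed power of $n$. The exponential of a moderate quantity is $\Lambda^{o(1)}$. Constants $C$ do not depend on $n$, whereas the constants in $O(\cdot)$ may.

\section{A sufficient condition for instability}

The following is a variant of the criterion in \cite[Section 3]{Sh}, with no saddle involved.

\begin{prop}\label{prop:suff}
Let $Y$ be a compact set that lies in the basin of a sink of $F$ and contains no periodic points. Suppose that there are sinks $p_j$ and points $y_j$ such that $\dist(p_j,y_j)\to0$ and the forward orbit of each $y_j$ meets $Y$. Then $A_M(F)$ is Lyapunov unstable and $F$ has infinitely many sinks.
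\end{prop}

\begin{proof}
The attractor contains every sink and lies in the non-wandering set. All points of $Y$ wander, so $M\setminus Y$ is a neighborhood of the attractor. The points $y_j$ approach the attractor, and their orbits leave this neighborhood.

A finite union of sink orbits is Lyapunov stable and disjoint from $Y$. Hence it cannot contain all the $p_j$.
\end{proof}

\section{Renormalization and the instability of attractors}

\subsection{Finitude of attractors}

Palis \cite{P} conjectured that a $C^r$-dense set of diffeomorphisms have only finitely many attractors, whose basins together have full measure. Each sink is an attractor, so Theorem~\ref{thm:main} has the following consequence.

\begin{cor}
For $\dim M\ge250$ and $12\le r\le\infty$, the diffeomorphisms with finitely many attractors are not dense in $\Diff^r(M)$. Moreover, among $C^r$ families parametrized by a closed ball, there is a nonempty open set of families that have infinitely many sinks and an unstable Milnor attractor at every parameter value.
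\end{cor}

For the second statement, take the families that lie in $\mathcal U$.

\subsection{Reduction of Theorem \ref{thm:main} to the correction lemma}

\begin{lem}[correction lemma]\label{lem:main}
For every large $n$ there exist a machine $U$, a positive integer $\mu$, and a cube $\Omega$ whose interior contains $K$ and all the sets $g_e(K_e)$, with the following properties.

The machine has a marked vertex $o$, a vertex $\omega$ without outgoing edges, a vertex whose only edge is the loop $x\mapsto x/2$ with box $K$, and disjoint pairs of \emph{twin} edges $\tw_k^\pm$, $0\le k\le3n$.

Choose any bits $b_{e,k}\in\{0,1\}$, $0\le k\le 3n$, for each edge $e$, the same for the two edges of a twin pair. Then there are affine embeddings $h_v\colon\Omega\to\Int K$, one for each vertex, with Lipschitz constants at most $1/4$. For each edge $e$ from $v$ to $v'$ there is a closed path $e_1\dots e_\ell$ at $o$, with $\ell\le4^n$. The maps $G_0=h_v$ and $G_j=g_{e_j}\circ G_{j-1}$ satisfy the following on a box $K_e^+$ whose interior contains $K_e$.
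\begin{itemize}
\item[a)] We have $G_{j-1}(K_e^+)\subset\Int K_{e_j}$, $\|DG_j\|_{C^{r-1}}\le\Lambda^{-1/2}$ and $G_\ell=h_{v'}\circ g_e$. Also, some path from $o$ to $\omega$ carries $h_\omega(K)$ through the interiors of its boxes into $\Int K$.
\item[b)] The count of $e_1\dots e_\ell$ is $\nu_e+\mu\sum_kb_{e,k}(\tw_k^+-\tw_k^-)$, where $\nu_e$ does not depend on the bits. The sum $\nu_e$ contains at most $\mu/100$ edges of the form $\tw_k^+$, and $\nu_{\tw_k^+}-\nu_{\tw_k^-}=\tw_k^+-\tw_k^-$.
\item[c)] For every perturbation $\phi$ there are fields $\xi_v\in V+cE$, with a common $c\in\rr$, and decompositions $G_{j-1}^*\phi_{e_j}=P_j+\rho_j$ such that
\[
\sum_jP_j=g_e^*\xi_{v'}-\xi_v,\qquad
\sum_j\|\rho_j\|_{C^r}\le\Lambda^{-1}\|\phi\|+O(\|\dv\phi\|_{C^{r-1}}).
\]
The fields $\xi_v$ and $P_j$ are polynomials of degree $O(1)$ with coefficients $O(\|\phi\|)$.
\end{itemize}
\end{lem}

The lemma is proved in Section~\ref{sec:proof}. Here we deduce the theorem from it.

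\subsubsection*{Renormalization}

Fix a large $n$. Then choose $\e$, $s$ and $\delta$, in this order, positive and sufficiently small. For a perturbation $\phi$, let $\lambda_e=\log\det(I+D\phi_e)$. Let $\bar\lambda_e$ be its value at the center of $K_e$, and put $\sigma_k=\bar\lambda_{\tw_k^+}-\bar\lambda_{\tw_k^-}$. For $i\ge0$, let $\mathcal P_i$ be the open set of perturbations such that
\begin{gather*}
\|\phi\|<\e,\qquad \|D\lambda_e\|_{C^{r-2}}<2^{-i}\delta\ \text{ for all }e,\\
|\bar\lambda_e|<2\mu s\ \text{ for }e\notin\{\tw_0^+,\dots,\tw_{3n}^+\},\qquad
|\sigma_k-(-2)^ks|<(2-2^{-i})\frac{s}{20n}.
\end{gather*}
Given $\phi$ and the bits, put $\tilde h_v=h_v\circ\exp\xi_v$, where $\exp$ denotes the time-one map. Define the renormalized perturbation $\phi'$ by
\[
g_e\circ(\id+\phi'_e)=\tilde h_{v'}^{-1}\circ f_{e_\ell}\circ\dots\circ f_{e_1}\circ\tilde h_v\quad\text{on }K_e .
\]
By a), this makes sense when $\e$ is small.

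\begin{prop}\label{prop:renorm}
If $\phi\in\mathcal P_i$, then $\phi'\in\mathcal P_{i+1}$ for a suitable choice of the bits.
\end{prop}

\begin{proof}
There are finitely many choices of bits, so our estimates are uniform in them. We have $\id+\phi_e'=\Theta_{\ell+1}\circ\dots\circ\Theta_0$, where
\[
\Theta_0=\exp\xi_v,\qquad
\Theta_j=G_{j-1}^{-1}\circ(\id+\phi_{e_j})\circ G_{j-1},\qquad
\Theta_{\ell+1}=\exp(-g_e^*\xi_{v'}).
\]
Put $P_0=\xi_v$, $P_{\ell+1}=-g_e^*\xi_{v'}$ and $\rho_0=\rho_{\ell+1}=0$. Since $G_{j-1}^{-1}$ is polynomial, $\Theta_j=\id+P_j+\rho_j+O(\e^2)$ in $C^r$.

All partial compositions are $\id+O(\e)$ in $C^r$. Precomposing with such a map changes $P_j$ by $O(\e^2)$ and at most doubles the norm of the remainder. Moreover, $\sum_{j=0}^{\ell+1}P_j=0$, and $\dv\phi_e=\lambda_e+O(\e^2)=O(s+\e^2)$ in $C^{r-1}$. Therefore
\[
\|\phi'\|\le2\Lambda^{-1}\e+O(s+\e^2)<\e .
\]

The Jacobians of $\Theta_0$ and $\Theta_{\ell+1}$ are mutually inverse constants. This gives the exact formula
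\[
\lambda'_e=\sum_{j=1}^\ell\lambda_{e_j}\circ G_{j-1}\circ\Theta_{j-1}\circ\dots\circ\Theta_0 .
\]
By a), $\|D\lambda_e'\|_{C^{r-2}}\le C4^n\Lambda^{-1/2}2^{-i}\delta<2^{-i-1}\delta$. Extend $\bar\lambda$ linearly to counts. Then b) gives
\[
\bar\lambda'_e=\bar\lambda(\nu_e)+\mu\sum_kb_{e,k}\sigma_k+O(2^{-i}\delta),\qquad
\sigma_k'=\sigma_k+O(2^{-i}\delta).
\]
The second equality yields the required bound on $\sigma_k'$, since $\delta$ is much smaller than $s$.

It remains to choose the bits. We have
\[
|\bar\lambda(\nu_e)|\le4^n\cdot2\mu s+\tfrac{\mu}{100}(2^{3n}+1)s<2^{3n-1}\mu s .
\]
Every integer of modulus at most $2^{3n-1}$ has an expansion $\sum_{k=0}^{3n}b_k(-2)^k$ with $b_k\in\{0,1\}$. For $e$ not of the form $\tw_k^+$, take the digits of an integer nearest to $-\bar\lambda(\nu_e)/(\mu s)$. Rounding contributes at most $\mu s/2$ to $|\bar\lambda'_e|$. The deviations of the $\sigma_k$ from $(-2)^ks$ also contribute at most $\mu s/2$. Hence $|\bar\lambda_e'|<2\mu s$.
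\end{proof}

\subsubsection*{The open set}

Let $\id+\phi_{\tw_k^+}$ be the homothety with Jacobian $\exp((-2)^ks)$, and let $\phi_e=0$ for all other edges. This perturbation belongs to $\mathcal P_0$. Add an edge from $\omega$ to the vertex with the contracting loop. Let it map $K$, by a translation and a positive homothety, into $\{x_1>0.6\}\cap\Int K$. This extra edge takes no part in the renormalization.

Place disjoint copies $\Psi_v(\Omega)$ of $\Omega$, one for each vertex and with the same orientation, in a coordinate ball of $M$. The edges now give orientation-preserving embeddings of disjoint boxes with disjoint images. We may enlarge the boxes slightly to smooth discs. By the disc theorem \cite[Ch.~8, \S3]{H}, two orientation-preserving embeddings of a finite disjoint union of $d$-discs into $\rr^d$ differ by a compactly supported diffeomorphism. So our maps extend to some $F_0\in\Diff^\infty(M)$.

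Let $\mathcal U$ be a small $C^{12}$-neighborhood of $F_0$. Every $F\in\mathcal U$ defines a perturbation $\phi^0\in\mathcal P_0$. The set $Y=\Psi_\omega(K)$ lies in the basin of a fixed sink of $F$ and does not contain that sink.

Proposition~\ref{prop:renorm} gives successive renormalizations $\phi^i\in\mathcal P_i$, with edge maps $f_e^i$. Put $\Psi_v^0=\Psi_v$ and $\Psi_v^{i+1}=\Psi_o^i\circ\tilde h_v$, where $\tilde h_v$ is the chart used to renormalize $\phi^i$. By induction, for each edge there is $k\ge1$ with $F^k\circ\Psi_v^i=\Psi_{v'}^i\circ f_e^i$ on $K_e$.

The contracting loop therefore gives a sink $p_i$ of $F$ at every level $i$. By the last sentence of a), an iterate of $F$ takes $\Psi_\omega^{i+1}(K)$ into $\Psi_\omega^i(K)$. So the orbit of $y_i=\Psi^i_\omega(0)$ meets $Y$. Both $p_{i+1}$ and $y_{i+1}$ lie in $\Psi_o^i(\Omega)$, whose diameter is $O(2^{-i})$. Proposition~\ref{prop:suff} applies, and Theorem~\ref{thm:main} follows from Lemma~\ref{lem:main}.

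\section{Proof of the correction lemma}\label{sec:proof}

\subsection{Model example}

Suppose that an edge should be the identity of the line but is in fact $x\mapsto x+\e$. Apply it, change the sign of $x$, apply it again, and change the sign again. The result is the identity for every $\e$.

This example assumes that the sign changes are exact and that both passages have the same error. Neither holds for an actual orbit. In particular, the orbit has to remember which passage it is making, so the two passages occur at different places.

In Sections~\ref{sec:machine} and~\ref{sec:tables} we arrange that the error depends on the place \emph{polynomially}, with a degree independent of the length of the program. In Sections~\ref{sec:algebra} and~\ref{sec:chains} we cancel such errors, including those of the auxiliary maps.

\subsection{The machine}\label{sec:machine}

\subsubsection*{Stacks}

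Put $\psi_\pm(y)=(y\pm3)/5$. A coordinate equal to $\psi_{s_k}\circ\dots\circ\psi_{s_1}(y)$, where $|y|\le1/10$, is said to hold the \emph{stack} $s_1\dots s_k$ over the value $y$.

The intervals $\psi_\pm([-1,1])$ and $[-1/5,1/5]$ are disjoint. So edges can push a symbol, pop a symbol, or branch according to whether a stack is empty or has top symbol $+$ or $-$. Two branches can be joined by pushing different symbols. They can also be joined by identity edges whose boxes are restricted to different ones of these intervals.

For example, a stack is moved to an empty coordinate by a loop that pops and pushes until the source is empty. The entrance of this loop is distinguished from the returning edges by the emptiness of the target. Moving the stack back restores its order. The count of a move depends only on the numbers of symbols $+$ and $-$ in the stack.

The coordinates $x_4,x_5$ will hold the \emph{program}, and $x_6,x_7$ the \emph{control word}. From now on $x$ denotes the vector of values under the stacks.

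\subsubsection*{Actions and instructions}

An \emph{action} is one of the following.
\begin{itemize}
\item One of the maps $x_1\mapsto px_1$ (for a prime $p\mid m$), $x_1\pe x_2$, $x_1\pe1/16$, $Q$, $\iota$, or its inverse. Each is a single edge.
\item A quarter turn $(x_1,x_i)\mapsto(x_i,-x_1)$. If $x_i$ holds a stack, we first move that stack to $x_8$ and afterwards move it back.
\item The map $\Lambda_j\colon x_1\mapsto2^{2^j}x_1$, $0\le j\le n$, or its inverse. The graph for $\Lambda_{j+1}$ runs one copy of the graph for $\Lambda_j$ twice. A symbol pushed on $x_6$ distinguishes the two runs. This takes at most $Cn$ edges and $C2^n$ steps.
\item Passage through the twins $\tw_k^\pm$. These are parallel identity edges with boxes $\{\pm x_1\ge2^{-n}\}\cap K$.
\item \emph{Halt}, which leads to the vertex $\omega$.
\end{itemize}

An \emph{instruction} is one of the following.
\begin{itemize}
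\item Move a symbol from $x_6$ to $x_7$, or back.
\item Exchange the two top symbols of $x_6$.
\item If the top symbol of $x_6$ is $+$, perform a given action.
\item \emph{Test}: if the two top symbols of $x_6$ differ, branch according to $\pm x_1\ge2^{-n}$, and exchange the symbols when $x_1>0$.
\end{itemize}
The branches of a conditional action are joined by the top symbol, which the action preserves. In a test, the two branches that are about to push the same pair of symbols are joined by the sign of $x_1$.

Give the instructions binary codes of equal length. Starting at $o$, the machine $U$ pops a code from $x_4$, executes the instruction, and pushes the code on $x_5$. It repeats this until $x_4$ is empty. Then it moves the program back and returns to $o$. We call this path a \emph{sweep}. Finally, add the isolated vertex with the contracting loop.

The machine has a moderate number of edges. Their maps belong to a finite set independent of $n$, and the sides of their boxes are at least $2/5$. After inserting identity edges, we may assume that at most two edges leave or enter any vertex. Two such edges have boxes, respectively images, that lie in $K$ on opposite sides of a hyperplane $x_i=c$, $c\in\{0,\pm3/10\}$, at distance at least $2^{-n}$ from it.

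\subsubsection*{Flowcharts}

A \emph{flowchart} has nodes of three kinds. An \emph{action node} has one entrance and one exit and carries a sequence of actions. A \emph{fork} has one entrance and two exits, selected by the sign of $x_1$. A \emph{join} has two entrances, labelled by signs, and one exit. Different exits are connected to different entrances.

We consider only runs with the following properties: $|x_i|\le1/10$ throughout; $|x_1|>2^{-n}$ at forks, joins and twins; each join is entered through the entrance labelled by the sign of $x_1$.

The machine $U$ executes any flowchart, one node per sweep. To see this, give each action node one cell of the control word, and each fork or join two adjacent cells. The single entrance of a fork and the single exit of a join correspond to the first cell. The labels $-$ and $+$ correspond to the first and second cells. The current cell holds $+$ and all others hold $-$.

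The program visits the cells of each node and issues its conditional actions or the test. Then it permutes the cells, by adjacent exchanges, so that each exit goes to the next entrance, and returns to the beginning of the control word.

For a flowchart of moderate size, all stacks have moderate height. A sweep then takes a moderate multiple of $2^n$ steps and passes through the interiors of the boxes.

\subsubsection*{Registers}

We use points of the form
\[
x=\Lambda^{-1}z+\Lambda^{-3}u,\qquad z\in\zz^d\text{ moderate},\qquad |u|\le n\Lambda .
\]
The coordinates of $z$ are the \emph{registers}, and $u$ is the \emph{datum}. Let $B_\pm$ be the ball of radius $n/\Lambda$ about $\pm\mathbf e_1$. Our flowcharts will consist of the following \emph{operations}.
\begin{enumerate}
\item A signed permutation of determinant $1$, which acts on both $z$ and $u$.
\item $z_i\pe\pm1$.
\item If $z_1=z_2=z_3=0$: one of $u_1\mapsto pu_1$, $u_1\pe u_2$, $\theta$, $Q$, $\Lambda_j$, or its inverse, applied to $u$.
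\item A fork or a join according to whether $z_i\ge c$.
\item If $z_1=0$ and $u\in B_\pm$: a fork, a join, or a passage through twins, according to this sign.
\item The \emph{adjuster} $A_e$, whose value is the identity. It is one action node. It adds $1/16$ to $x_1$. Then, for each $k$, it performs (twins $k$, $\iota$, $\iota$) if $b_{e,k}=1$, and ($\iota$, twins $k$, $\iota$) if $b_{e,k}=0$. Finally it subtracts $1/16$ from $x_1$. Twin edges share one adjuster.
\end{enumerate}

Each operation takes a moderate number of actions. Quarter turns generate the signed permutations of determinant $1$. For a power of two $\rho\in[\Lambda^{-3},1]$, the shear $x_1\pe\rho x_2$ is obtained by contracting $x_2$, shearing, and expanding $x_2$ again. Its commutator with $x_2\pe1/16$ is $x_1\pe\rho/16$. This provides the small translations.

To apply $Q$ to $u$, divide $x_1$ by $\Lambda^3$, apply $Q$ to $x$, and multiply $x_1$ by $\Lambda^3$. For operation 4, subtract $(c-\frac12)/\Lambda$ from $x_i$, multiply it by $2^{2-n}\Lambda$, test its sign, and undo the preparations. For operation 5, use the factor $\Lambda^3/16$ on $x_1$.

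These descriptions have the following consequence.

\begin{itemize}
\item[$(*)$] Fix an operation of a moderate flowchart and a moment of its execution by $U$. In case 4 also fix $z_i$, and in case 5 fix the sign. The point of $U$ at this moment is the image of the initial $x$ under a fixed element of $\G$. This element has degree at most $2$. Its inverse derivative has degree at most $1$ and norm at most $\Lambda^{3+o(1)}$. As $z$ and $u$ vary, the point stays in a set of diameter at most $\Lambda^{-1+o(1)}$.
\end{itemize}

Suppose that a field from $V_{r-1}$ is attached to each such moment. Pulling these fields back to the variable $u$ and summing, we obtain an object of the following kind.

\begin{defin}
An \emph{error assignment} attaches to each operation of a flowchart a polynomial in $z$ of degree at most $D$ with values in $V_D$. In case 4 there is a separate polynomial for each value of $z_i$, and in case 5 for each sign. The error of a run is the sum (\ref{eq:error}), formed with the maps applied to $u$.
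\end{defin}

All assertions about errors below hold for every error assignment. The constructions do not depend on the assignment.

The count of an operation depends only on the operation and the outcome of its test. Changing a bit $b_{e,k}$ permutes three consecutive instructions, none of which moves a whole stack. So every move of a stack still sees the same numbers of symbols. Hence the only count that changes is that of $A_e$. It changes by $\tw_k^+-\tw_k^-$ when $b_{e,k}$ goes from $0$ to $1$.

\subsection{Reading a table}\label{sec:tables}

The error of operation 4 depends arbitrarily on the tested register. We now remove this dependence. Below, $t$ and $y$ are registers, and $[\,\cdot\,]$ denotes the indicator of a condition.

\begin{prop}\label{prop:lookup}
Let $a$ be an integer function on a moderate interval of integers, with moderate values. There is a flowchart of moderate size and running time that performs $y\pe a(t)$ and does not change $u$. It uses at most $210$ auxiliary registers, which are zero at the start and at the end.

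On each level set of $a$, its error is a polynomial of degree at most $D'$ in the registers. Its count is an affine function of $a(t)$. For $a(t)=\pm t$, the error can be made a single polynomial on the whole interval.
\end{prop}

\begin{proof}
After adding constants, we may assume that $0\le t<L$ and $a\ge0$. Subtraction of $a(t)$ is treated in the same way as addition. In every routine below, the path taken depends only on the argument $t$.

Given a partition of the interval, we say that a routine has \emph{defect} $j$ if its error, for $t$ in a part $I$, has the form $P_I+C_t$. Here $P_I$ is a polynomial in all the registers. The term $C_t$ depends arbitrarily on $t$ and is a polynomial of degree less than $j$ in the other registers. Defect $0$ means that $C_t=0$. We keep track of $\deg P_I$ at the end.

The \emph{direct} routine separates the values of $t$ by forks, adds $a(t)$, and joins the branches again. It has defect $D+1$, with $P_I=0$.

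A routine for $[t=c]$ gives a fork by the condition $t=c$: compute the indicator in an auxiliary register, fork on that register, and clear it on each branch. Reversing these steps gives a join.

For $\kappa\in\{0,1\}$, consider the following \emph{scan}, with auxiliary registers $s,q,w$.
\begin{enumerate}
\item Join the entrance with the returning branch by the condition $s=0$.
\item $q\pe[s=0]$.
\item $w\pe a(t)$; \ if $q=1$, then $y\pe w$; \ $w\me a(t)$.
\item $q\me[s=0]$.
\item If $t=L-1$, add $(1-L,\,1-\kappa L)$ to $(t,s)$. Otherwise add $(1,1)$. Join the two branches by the condition $t=0$.
\item Exit if $s=(1-\kappa)L$. Otherwise return to line 1.
\end{enumerate}
Let $t_0$ be the initial value of $t$. The scan makes $L$ rounds, one for each value of $t$. It adds $a(t_0)$ to $y$ in the first round, and it restores all other registers. At the start of a round, $s=t-t_0$ if $\kappa=1$, and $s=t-t_0+L[t<t_0]$ if $\kappa=0$.

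We will use the following observation twice. Suppose that a subroutine of defect $j\ge1$ is called once for each value of its argument, in a range independent of $t_0$. Regard its terms $C$ as polynomials in the initial values of the registers other than $t$. The registers passed to it differ from these initial values by constants that depend on $t_0$ and on the round. Such shifts do not affect the homogeneous part of degree $j-1$. So this part of the sum of the terms $C$ does not depend on $t_0$, and can be included in $P_I$. What remains has degree less than $j-1$.

\emph{Step 1: equality tests.} Let $a(t)=[t=c]$, with the partition into $\{t<c\}$, $\{c\}$ and $\{t>c\}$. Suppose that all such functions have routines of defect $j\ge1$. Use them in the scan with $\kappa=0$, and perform $y\pe w$ directly. Both $t$ and $s$ run through fixed ranges, so the observation applies to every equality subroutine.

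Consider the polynomial parts. In lines 1, 2 and 4, split the rounds by comparing $t$ with $t_0$. In line 3, also compare $t$ with $c$. In line 5 use the intervals $[0,t_0)$, $[t_0,L-1)$ and $\{L-1\}$. In line 6, compare the new value of $t$ with $t_0$.

Fix the part that contains $t_0$. We are then summing fixed polynomials over intervals whose ends are constant or differ from $t_0$ by a constant. The sums are polynomials in $t_0$ and the other registers, and their degree is higher by at most one. So the scan has defect $j-1$.

The total count of each equality subroutine is independent of $t_0$. Hence the count of the scan depends only on $a(t_0)$. After $D+1$ repetitions of this construction we have equality routines of defect $0$. Only these are used from now on.

\emph{Step 2: the function $a(t)=t$.} While $t\ne0$, add $(-1,1,1)$ to $(t,w,y)$. The entrance of this loop is joined by the condition $w=0$. Then move $w$ back to $t$ by a similar loop. The error is a sum of polynomials over intervals, so it is a polynomial. The count is affine in $t_0$.

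\emph{Step 3: arbitrary $a$.} Take the partition into level sets. Suppose that $a$ has a routine of defect $j\ge1$. Use it in the scan with $\kappa=1$, and perform $y\pe w$ by Step 2. The observation applies to both calls in line 3.

Fix $a(t_0)$. Outside line 3 we have $w=0$, and the errors sum to a polynomial as in Step 1. In line 3, first sum the polynomial parts over all $t$, with $s=t-t_0$, with $q=0$ and with the final value of $y$. Each term is polynomial in $t_0$, and the range is fixed. Then replace the term $t=t_0$ by its true value. This correction is a polynomial on the level set. So the scan has defect $j-1$.

Only the count of $y\pe w$ depends on $t_0$, and it is affine in $a(t_0)$. After $D+1$ repetitions the defect is $0$.

There are at most $2(D+1)+1=51$ levels of nesting. Each adds at most four registers and raises the degree by at most one. Since $D+51=D'$, the proof is complete.
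\end{proof}

\subsubsection*{Letters and tables}

An \emph{address} is a number $t\in N_*^{-1}\zz$, where $N_*$ is a bounded integer to be fixed in Section~\ref{sec:chains}. It is stored as $z=N_*t\,\mathbf e_d$. We use the following \emph{letters}:
\begin{itemize}
\item a fixed finite set of \emph{linear} letters, whose values generate $\Gamma$ as a semigroup;
\item $\theta^{\pm1}$, $Q^{\pm1}$ and $\Lambda_j^{\pm1}$;
\item the \emph{jump} $J$, the adjusters $A_e$, the \emph{twin letters} $T_k$ and the \emph{switch} $S$, all with the identity as value; $T_k$ and $S$ are applied only to $u\in B_\pm$;
\item halt.
\end{itemize}

A \emph{table} assigns letters to finitely many addresses. It also assigns distinct \emph{successors} to the addresses that do not carry halt. The successor of $t$ is $t+2$, unless the letter at $t$ is $J$.

One \emph{step} applies the letter at $t$ to $u$ and passes to the successor. There is one exception. If the letter is $S$ and $u\in B_+$, then $t$ is first replaced by $t+1$, which must also carry $S$. Thus a switch can separate $B_+$ from $B_-$. It can also bring together a datum in $B_+$ at the address $t$ and a datum in $B_-$ at the address $t+1$.

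\begin{prop}\label{prop:table}
For a suitable set of linear letters, every table with moderate addresses is executed by a moderate flowchart, in moderate time per step, with the following properties.

The error of a step is a polynomial in $t$ of degree at most $D'$. Its values lie in $V_D$, or in $V_{2D+1}$ for $Q^{\pm1}$. This polynomial depends only on the letter, on the ball for $S$ and $T_k$, and on the increment of the address for $J$.

The count of a step from $t$ to $t'$ is $\nu(\text{letter},\text{ball})+(t'-t)\nu_*$, with a common $\nu_*$. Moreover, $\nu(T_k,B_+)-\nu(T_k,B_-)=\tw_k^+-\tw_k^-$.
\end{prop}

\begin{proof}
Use Proposition~\ref{prop:lookup} to compute the number of the letter in a register $y$. Fork on $y$, clear it, execute the letter, restore $y$, join on $y$, and subtract the number of the letter again. Here $S$ and $T_k$ are executed by operation 5.

Next compute the increment of $z_d$ in $y$ and add $y$ to $z_d$. Then clear $y$ by a look-up at the new address. This is possible because successors are distinct. All assertions now follow from Proposition~\ref{prop:lookup}, provided that the linear letters can be executed with polynomial errors and constant counts.

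Operations 1 and 3 give the generators of $\Gamma$ that do not involve the last coordinate, and their inverses. One more letter is obtained by running the following routine twice, with a flag register to distinguish the runs. Permute $x_1,x_2,x_d$ cyclically, so that the address goes to $z_1$. Perform $z_d\pe z_1$ and $z_1\me z_d$. Change the signs of $x_3$ and $x_d$.

The routine is called at $t$ and at $-t$. So the address is restored and the error is polynomial. The count of one call is affine in its argument, so the total count is constant. The value of this letter on $u$ is a signed permutation that moves the last coordinate. Together with the previous letters it generates $\Gamma$ as a semigroup.
\end{proof}

\subsection{Averaging and rigidity}\label{sec:algebra}

In this subsection, products of maps are written in the order of application, and $g\phi$ means $g^*\phi$. The error $\Phi$ of a word then satisfies $\Phi(ww')=\Phi(w)+w\Phi(w')$.

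A \emph{design} is a nonempty finite sequence of affine maps $M_i$ such that $\sum M_i^*=0$ on $V$. This is a form of the averaging sets of \cite{SZ}.

\begin{prop}\label{prop:design}
\begin{itemize}
\item[a)] There is a design $M_1,\dots,M_N$ in $\Gamma$ with $M_1=M_N=I$.
\item[b)] For every $\rho\in R$ and every weight $\chi$, we have $\rho\pi_\chi=\sum n_ig_i^*$ on $V$, where $g_i\in\Gamma$, $n_i\in\zz$ and $\sum n_i=0$.
\item[c)] There is a design in $\Gamma$ whose length is coprime to $N$.
\end{itemize}
\end{prop}

\begin{proof}
a) An $SO(d)$-invariant polynomial field has the form $p(|x|^2)E$. It is divergence-free only if $p=0$. So the Haar average of $M^*$ on $V$ vanishes.

The group $SO(d)\cap\Gamma$ is dense in $SO(d)$, since it contains the rotations by $\arccos(3/5)$ in the coordinate planes. Suppose that $0$ is not in the convex hull of the corresponding operators $M^*$. Then some linear functional is nonnegative on all of them and positive on one of them. This contradicts the vanishing of the average.

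The operators are rational, so some vanishing convex combination has rational coefficients. Clear the denominators, multiply by the inverse of one element, and take the resulting sequence twice.

b) Let $\chi\ne0$. Multiply $\prod_{\chi'\ne\chi}(\tau_0^*-\chi'(\tau_0))$ by a power of $2$ that makes its coefficients integers. Their sum is zero, because of the factor with $\chi'=0$. The resulting operator is a unit of $R$ times $\pi_\chi$. Multiplying by integers and by diagonal matrices, we obtain every $\rho\pi_\chi$.

For $\chi=0$, let $\alpha_{ij}$ be the weight of $x_j\partial_i$. The operator $\pi_0(g_{ji}-1)\pi_{\alpha_{ij}}(g_{ij}-1)$ sends $\sum a_kx_k\partial_k$ to $(a_i-a_j)(x_i\partial_i-x_j\partial_j)$. The sum over $i<j$ is therefore multiplication by $d$ on $V^0$. Now replace $\pi_{\alpha_{ij}}$ by $(\rho/d)\pi_{\alpha_{ij}}$ and precompose with $\pi_0=1-\sum_{\chi\ne0}\pi_\chi$.

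c) By b), there is a relation $1-\sum n_ig_i^*=0$ with $\sum n_i=0$. Add translates of the design from a) until all coefficients are nonnegative. The length obtained is $1$ modulo $N$.
\end{proof}

We record a computation that will be used twice. Let $g$ be one of $g_{ij}$, $\theta$, $Q$. Then $g=\exp X$ for a monomial field $X$ of some weight $\alpha$. The field $X$ spans $V^\alpha$ and is fixed by $g$. If $\tau\in\Gamma$ is positive diagonal and $k=\alpha(\tau)$ is an integer, then $\tau g=g^k\tau$. Put
\[
\mathsf A_\tau=\tau-(1+g+\dots+g^{k-1}).
\]
Take $\tau=\tau_0^{\pm1}$, with the sign for which $k$ is an integer, and put
\[
\mathsf B=\sum_{\chi\ne\alpha}(\chi(\tau)-k)^{-1}\pi_\chi,\qquad \mathsf N=\sum_{i<k}(g^i-1).
\]
Consider these operators on the smallest $g$-invariant space that contains $V_{2D+1}$. This space is graded by weights and lies in $V$. The operator $\mathsf N$ kills $V^\alpha$ and raises weights by positive multiples of $\alpha$. Hence $\mathsf{BN}$ is nilpotent, and
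\begin{equation}\label{eq:root}
1-\pi_\alpha=\sum_{i\ge0}(\mathsf{BN})^i\,\mathsf B\mathsf A_\tau .
\end{equation}

\begin{prop}\label{prop:linear}
Consider a finite alphabet whose values $g_a$ generate $\Gamma$ as a semigroup. There are words $w_a$ with values $g_a$ that have the following property. If each letter has the same error from $V_D$ at all its occurrences, then the error of $w_a$ is $g_a\eta-\eta$. Here $\eta\in V_D$ is independent of $a$ and depends linearly on the errors of the letters.
\end{prop}

\begin{proof}
Let $\mathcal E$ be the space of possible errors of the letters. We regard $\Phi(w)$ as an element of $V_D\otimes\mathcal E^*$.

\emph{Inverses.} Extend a given word $w$ to a word $p$ of value $I$ that has, for each $i$, a prefix $p_i$ of value $M_i^{-1}$. Take $p_1$ empty and write $p=p_iq_i$. Then $\Phi(q_ip_i)=M_i\Phi(p)$. So the word $\prod_iq_ip_i$ has value $I$ and error $0$. It begins with $w$, and we write it as $w\bar w$.

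It follows that the errors of words of value $I$ form a $\Gamma$-invariant subgroup $\mathcal N$. By Proposition~\ref{prop:design} b), the quotient $W=(V_D\otimes\mathcal E^*)/\mathcal N$ is an $R$-module graded by weights. The error induces a map $c\colon\Gamma\to W$ with $c(gh)=c(g)+gc(h)$.

It suffices to show that $c$ is a coboundary, that is, $c(g)=(g-1)\eta$ for some $\eta\in W$. Indeed, after lifting $\eta$, the discrepancy for each letter lies in $\mathcal N$. We cancel it by prefixing a word of value $I$.

\emph{Diagonal matrices.} The operator $\tau_0-1$ is invertible on the nonzero weights. After subtracting a coboundary, we may assume that $c(\tau_0)\in W^0$. Every positive diagonal $\tau$ commutes with $\tau_0$, so $c(\tau)\in W^0$ as well.

Let $g=g_{ij}$ and suppose that $k=\alpha(\tau)$ is an integer. The relation $\tau g=g^k\tau$ gives
\[
\mathsf A_\tau c(g)=(g^k-1)c(\tau)=k(g-1)c(\tau)\in W^\alpha .
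\]
By (\ref{eq:root}), $c(g)\in W^\alpha$. The left-hand side therefore vanishes for all such $\tau$. Since $k$ is a unit, $(g-1)c(\tau)=0$.

These $\tau$ generate the positive diagonal group, on which $c$ is a homomorphism. So every $c(\tau)$ is $\Gamma$-invariant. By Proposition~\ref{prop:design} b), $W$ has no nonzero invariant elements. Thus $c(\tau)=0$.

\emph{Shears.} Signed permutations identify all the groups $W^{\alpha_{ij}}$ with one $R$-module. Write $c(g_{ij})=x_j\partial_i\otimes\beta_{ij}$, with $\beta_{ij}$ in this module. This means that the coefficient of the shear is $1+\beta_{ij}$, to first order.

The shear $g_{ik}$ is a commutator of $g_{ij}$ and $g_{jk}$, and coefficients multiply under this commutator. Hence $\beta_{ik}=\beta_{ij}+\beta_{jk}$ for distinct $i,j,k$. It follows that $\beta_{ij}=a_i-a_j$, where $a_i=d^{-1}\sum_{j\ne i}\beta_{ij}$ and $\sum a_i=0$. So $c$ is the coboundary of $\sum a_ix_i\partial_i\in W^0$.
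\end{proof}

\begin{prop}\label{prop:nonlinear}
Suppose that the elements of $\Gamma$ have no error, that $\theta$ and $Q$ have fixed errors in $V_{2D+1}$, and that the words $\theta\theta^{-1}$ and $QQ^{-1}$ have error $0$. Then every $g\in\G$ is the value of a word with error $c\,(gE-E)$. The words do not depend on the errors. The number $c$ depends linearly on the errors and does not depend on $g$.
\end{prop}

\begin{proof}
The errors of words of value $I$ are closed under sums, negation and pullback. For $g=\theta$ or $g=Q$, with error $\phi_g$, the word $\tau g\tau^{-1}g^{-k}$ has error $\mathsf A_\tau\phi_g$. By (\ref{eq:root}) and Proposition~\ref{prop:design} b), we can cancel $(1-\pi_\alpha)\phi_g$.

We thus obtain words that realize, to first order, the maps $x_1\pe1+c$ and $x_1\pe(1+c')x_2x_3$. Conjugation gives the same maps with any other indices.

A commutator of two such maps is a shear with coefficient $1+c+c'$. Its inverse, followed twice by the exact shear, has coefficient $1-c-c'$. The commutator of $x_4\pe(1-c-c')x_3$ with $x_1\pe(1+c')x_2x_4$ is, to first order, $x_1\pe(1-c)x_2x_3$.

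It remains to note that $\theta E-E=\partial_1$, that $QE-E=-x_2x_3\partial_1$, and that linear maps fix $E$.
\end{proof}

\subsection{Exact chains}\label{sec:chains}

We return to tables, where errors are polynomials in the address. Given a polynomial $\xi(t)$ whose values are vector fields, define the \emph{reduced error} of a run with value $g$, from $t$ to $t'$, as its error minus $g^*\xi(t')-\xi(t)$. Reduced errors also add up by the rule (\ref{eq:error}). A run is \emph{exact} if its reduced error is zero.

\subsubsection*{Linear maps}

Suppose that the generators of $\Gamma$ are represented by words whose reduced errors have degree at most $j$ in the initial address. At the start this holds for the linear letters, with $j=D'$ and $\xi=0$.

Treat these words as the letters of Proposition~\ref{prop:linear}, with the coefficients of $t^j$ as their errors. Shifting the address does not change these coefficients. So the new words have reduced errors $t^j(g^*\eta-\eta)$ plus terms of lower degree. Adding $t^j\eta$ to $\xi$ removes the leading term.

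After $D'+1$ such substitutions, every element of $\Gamma$ is represented by a word that is exact at every address. From now on linear maps are represented in this way, and $I$ by the empty word.

\subsubsection*{Jumps}

Let $\psi(t)$ be a polynomial of degree at most $D'$ with values in $V$. For any design and any numbers $s_{l,i}$,
\begin{equation}\label{eq:avg}
\sum_{i_0,\dots,i_{D'}}M_{i_0}^*\cdots M_{i_{D'}}^*\,\psi(t+s_{0,i_0}+\dots+s_{D',i_{D'}})=0,
\end{equation}
because each summation lowers the degree in $t$.

Take the design from Proposition~\ref{prop:design} a), and fix $N_*=N^{D'+1}$. Let $p$ be a word of value $I$ whose reduced error has values in $V$. Denote by $\langle p\rangle$ the result of applying the substitution $p\mapsto\prod_iM_i\,p\,M_i^{-1}$ a total of $D'+1$ times. By (\ref{eq:avg}), $\langle p\rangle$ is exact. It contains $N_*$ copies of $p$, and it begins and ends with one of them.

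Consider $\langle J\rangle$, with the same increment for all copies of $J$. Choosing this increment in $N_*^{-1}\zz$, we get an exact run between any two integer addresses. Its intermediate addresses lie at bounded distance from the points that divide the segment into $N_*$ equal parts.

A \emph{site} is a word of bounded length, without $J$, written at successive addresses. We \emph{connect} one site to another by two runs $\langle J\rangle$, through a new intermediate address. A sequence of connected sites is a \emph{chain}.

The position of each site will be a linear form in free parameters, plus a bounded integer. Different sites will have different forms. Unless stated otherwise, each site and each intermediate address gets a parameter of its own. Then all sites, intermediate addresses and division points have pairwise distinct forms.

If there are moderately many forms, the product of their differences is a nonzero polynomial of moderate degree. So it is nonzero at some point with moderate integer coordinates. Multiplying this point by a large bounded integer, we place all the chains in one table without overlaps.

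\subsubsection*{The remaining maps}

Let $a$ be one of $\theta$, $Q$, $\Lambda_j$, and let $\psi_a(t)$ be its reduced error. Write $\langle aa^{-1}\rangle=a\bar a$. The word $\bar a$, placed at $t+2$, has value $a^{-1}$ and cancels $\psi_a(t)$.

Take new parameters $\zeta_0,\dots,\zeta_{D'}$ and put $\zeta_I=\sum_{i\in I}\zeta_i$. Place $a$ at $\zeta_I$ for each $I$ of odd size. Place $\bar a$ at $\zeta_I+2$ for each nonempty $I$ of even size. Connect these sites alternately, starting and ending with $a$. The chain has value $a$ and reduced error
\[
\sum_{I\ne\emptyset}(-1)^{|I|-1}\psi_a(\zeta_I)=\psi_a(0),
\]
because a finite difference of order $D'+1$ kills $\psi_a$. This error is the same for all copies of the chain. Exchanging the roles of $a$ and $\bar a$, we get a chain with value $a^{-1}$ that cancels it.

The hypotheses of Proposition~\ref{prop:nonlinear} now hold for chains. Add the resulting field $cE$ to $\xi(t)$. This does not change the reduced error of any run whose value is linear. We conclude that \emph{every element of $\G$ is the value of an exact chain}.

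For $\Lambda_j^{\pm1}$ we keep the chains just constructed. They need not be exact, but they have bounded length and cancel each other exactly.

\subsubsection*{Switches and twins}

A design remains a design after conjugation by a translation. Conjugate our design so that its elements fix $\pm\mathbf e_1$. Place $N_*$ copies of $S$ at the addresses $t+j\zeta$, $0\le j<N_*$, where $t$ and $\zeta$ are new parameters. Conjugate these copies, by means of exact chains, with the products that appear in (\ref{eq:avg}), where $s_{l,i}=(i-1)N^l\zeta$.

The result is a chain $S_\pm$ of value $I$. It is defined and exact on data within distance $C/\Lambda$ of $\pm\mathbf e_1$. The copies may be visited in any order, and the copy $j=0$ needs no conjugation. We use this in two ways.
\begin{itemize}
\item If $S_+$ and $S_-$ start with this copy, at a common address, they form an exact branching.
\item If they end with it, at the addresses $t$ and $t+1$ respectively, they form an exact merging.
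\end{itemize}

Apply the same construction at $\mathbf e_1$ to the words $T_k\iota\iota$ and $\iota T_k\iota$. Use both designs of Proposition~\ref{prop:design}. Their lengths are coprime, so by concatenation we obtain exact chains with any sufficiently large number of copies. Denote the chains with $l$ copies of these two words by $W^l_+$ and $W^l_-$. They consist of the same letters, but $T_k$ is applied in $B_+$ in the first and in $B_-$ in the second. Fix a bounded $l$ for which $W_\pm^l$ and $W_\pm^{l+1}$ exist.

\subsection{End of the proof}

\subsubsection*{Squeezing the boxes}

A switch accepts only data in two tiny balls, whereas $U$ branches on large boxes. The next proposition bridges this gap. Put $X_\pm=\{u\in K\colon\pm u_1\ge2^{-2n}\}$.

\begin{prop}\label{prop:squeeze}
There is a word $\Pi$ of moderate length, in the maps $\Lambda_j^{-1}$ and finitely many fixed elements of $\G$, that takes $X_\pm$ to within distance $C/\Lambda$ of $\pm\mathbf e_1$. The value of each prefix has degree at most $2^{Cn}$. On $X_\pm$ it is bounded, and its inverse derivative has norm at most $\Lambda^{3+o(1)}$.
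\end{prop}

\begin{proof}
Let $q(y)=(3y-y^3)/2$ and $H_\e(u_1,u_2)=(q(u_1)-\e u_2,\,u_1)$. The map $H_\e$ multiplies $u_2$ by $\e$ and then applies $H_1$. A commutator of $Q$ with $u_3\pe u_2^k$ is $u_1\pe u_2^{k+1}$, so $H_1\in\G$. Since $H_\e$ is odd, it suffices to treat $X_+$.

We have $q(y)\ge\frac{11}8y$ on $[0,\frac12]$, and $1-q(y)=(1-y)^2(2+y)/2$. Apply $H_\e$ with $\e=2^{-3n}$ a total of $10n$ times. Throughout, $|u_1|,|u_2|\le1+2\e$. The coordinate $u_1$ grows by a factor of at least $5/4$ at each step until it reaches $1/2$, which takes at most $7n$ steps. After a bounded number of further steps it satisfies $|u_1-1|\le1/8$, and this inequality persists.

Put $\delta_j=2^{-2^j}/4$. If $|u_1-1|\le\delta_j$, then after applying $H_{\delta_j^2}$ we have $|u_1-1|\le4\delta_j^2=\delta_{j+1}$. Apply these maps for $j=0,\dots,n-1$. Finally, divide $u_2,\dots,u_d$ by $\Lambda$.

There are $11n$ cubic maps in all. Each satisfies $\|(DH_\e)^{-1}\|\le C/\e$, and the product of the numbers $\e$ is $\Lambda^{-2+o(1)}$. The last step contributes one more factor $\Lambda$.
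\end{proof}

We realize $\Pi$ and $\Pi^{-1}$ by chains, letter by letter. If an exact chain of value $I$ stands between them, the whole chain is exact, because the errors of the $\Lambda_j^{\pm1}$ cancel in pairs.

\subsubsection*{The table}

Give each vertex $v$ of $U$ an address $t_v$, and put halt at $t_\omega$. Let $\mu\ge100(l+1)$ be a bounded multiple of $N_*$. For each edge $e$ from $v$ to $v'$, we connect $t_v$ to $t_{v'}$ by a chain made of three parts.

\begin{enumerate}
\item Suppose that two edges leave $v$. Take an affine map $Z\in\G$, from a fixed finite set, that sends their boxes into $X_+$ and $X_-$. The two chains start with a common part $Z\Pi$, branch through $S_\pm$, and continue with $\Pi^{-1}Z^{-1}$. If only one edge leaves $v$, omit this part.
\item Next come an exact chain with value $g_e$ and $\mu/N_*$ copies of $\langle A_e\rangle$.
\item Suppose that two edges enter $v'$. Choose $Z$ for their images. Each chain applies $Z\Pi$. They merge through $S_\pm$ and end with a common part $\Pi^{-1}Z^{-1}$. If only one edge enters $v'$, omit this part.
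\end{enumerate}
For the twins $\tw_k^+$ and $\tw_k^-$, insert right after the branching chain, respectively,
\[
W_+^{l+1}\,W_-^l\;\iota\,S_-S_-\,\iota
\qquad\text{and}\qquad
\iota\,W_+^l\,W_-^{l+1}\,S_+S_+\,\iota .
\]

The chain of $e$ is defined on $K_e$, has value $g_e$, and is exact. In other words, for every error assignment its error is
\begin{equation}\label{eq:final}
g_e^*\xi(t_{v'})-\xi(t_v),
\end{equation}
where $\xi$ depends linearly on the assignment.

The table is moderate. Let $U$ execute the flowchart given by Proposition~\ref{prop:table}. Define $h_v(u)$ as the point at $o$ that holds the program, the control word for the beginning of a step, the address $t_v$ and the datum $u$. This is an affine map with Lipschitz constant at most $\Lambda^{-3}$. For $\Omega$ take any sufficiently large fixed cube. The chain of $e$ gives a closed path at $o$. Its length is a moderate multiple of $2^n$, hence at most $4^n$.

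\subsubsection*{Counts}

The bits affect only the counts of the adjusters. The chain of $e$ contains $A_e$ exactly $\mu$ times and contains no other adjuster. If all bits vanish, edges of the form $\tw_k^+$ are used only by the twin letters, at most $l+1$ times.

The chains of $\tw_k^+$ and $\tw_k^-$ have the same initial and final addresses. They consist of the same letters applied in the same balls, except that one letter $T_k$ is applied in $B_+$ in the first chain and in $B_-$ in the second. By Proposition~\ref{prop:table}, their counts differ by $\tw_k^+-\tw_k^-$. This proves b) of Lemma~\ref{lem:main}.

\subsubsection*{Estimates}

Consider the map that has been applied to the datum at the start of some operation in the chain of $e$. It is a prefix of $\Pi$, possibly empty, preceded and followed by elements of a fixed finite subset of $\G$. Inside a word $\bar a$ it may in addition be followed by one expansion $\Lambda_j$ and a signed permutation.

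So $|u|\le C\Lambda$ throughout, as the operations require. By Proposition~\ref{prop:squeeze} and $(*)$, on $K_e$ we have
\[
\deg G_j\le2^{Cn},\qquad \operatorname{diam}G_j(K_e)\le\Lambda^{-1+o(1)},\qquad
\|(DG_j)^{-1}\|\le\Lambda^{9+o(1)} .
\]
In the last bound, the three factors $\Lambda^3$ come from $\Pi$, from the scale of the datum, and from $(*)$.

The entries of $(DG_j)^{-1}$ are polynomials, since the Jacobian is constant. By Markov's inequality, differentiating a polynomial of degree $k$ on $K_e$ multiplies its supremum by at most $5k^2$. Therefore
\begin{equation}\label{eq:markov}
\|DG_j\|_{C^{r-1}}\le\Lambda^{-1+o(1)},\qquad\|(DG_j)^{-1}\|_{C^r}\le\Lambda^{10}.
\end{equation}
These bounds, and the inclusions in the interiors of the boxes, persist on a slightly larger box $K_e^+$. The letter at $t_\omega$ provides the path to $\omega$. This proves a).

Finally, let $\phi$ be a perturbation. For each set of small diameter described in $(*)$, choose a point of that set. Take the Taylor polynomial of degree $r-1$, at this point, of the field attached to the next edge. Apply a fixed linear projection onto $V_{r-1}$. The projection changes the polynomial by $O(\|\dv\phi\|_{C^{r-1}})$.

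The resulting fields define an error assignment that depends linearly on $\phi$. Let $P_j$ be their pullbacks by $G_{j-1}$, and put $\xi_v=\xi(t_v)$. Then (\ref{eq:final}) is the identity required in c).

On $G_{j-1}(K_e^+)$, the $k$-th derivative of the Taylor remainder is at most $\Lambda^{k-r+o(1)}\|\phi\|$ for $0\le k\le r$. By (\ref{eq:markov}), its composition with $G_{j-1}$ has $C^r$-norm at most $\Lambda^{-r+o(1)}\|\phi\|$. Its pullback therefore has $C^r$-norm at most $\Lambda^{10-r+o(1)}\|\phi\|$.

Since $r=12$, the sum of these norms over at most $4^n$ steps is less than $\Lambda^{-1}\|\phi\|$ for large $n$. This proves c), and with it the correction lemma and Theorem~\ref{thm:main}. \qed

\begin{thebibliography}{BMP}

\bibitem[B]{B} P. Berger: Generic family with robustly infinitely many sinks, Invent. Math. \textbf{205} (2016), 121--172.

\bibitem[BD]{BD} C. Bonatti, L. J. D\'iaz: Persistent nonhyperbolic transitive diffeomorphisms, Ann. of Math. \textbf{143} (1996), 357--396.

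\bibitem[BMP]{BMP} M. Benedicks, M. Martens, L. Palmisano: Newhouse laminations, arXiv:1811.00617.

\bibitem[DRS]{DRS} B. Durand, A. Romashchenko, A. Shen: Fixed-point tile sets and their applications, J. Comput. System Sci. \textbf{78} (2012), 731--764.

\bibitem[G]{G} P. G\'acs: Reliable cellular automata with self-organization, J. Stat. Phys. \textbf{103} (2001), 45--267.

\bibitem[GO]{GO} O. Goldreich, R. Ostrovsky: Software protection and simulation on oblivious RAMs, J. ACM \textbf{43} (1996), 431--473.

\bibitem[H]{H} M. W. Hirsch: Differential Topology, Springer, 1976.

\bibitem[IS]{IS} Yu. S. Ilyashenko, I. S. Shilin: Relatively unstable attractors, Proc. Steklov Inst. Math. \textbf{277} (2012).

\bibitem[K]{K} I. Kan: Open sets of diffeomorphisms having two attractors, each with an everywhere dense basin, Bull. Amer. Math. Soc. \textbf{31} (1994), 68--74.

\bibitem[KLV]{KLV} K. Khodjasteh, D. A. Lidar, L. Viola: Arbitrarily accurate dynamical control in open quantum systems, Phys. Rev. Lett. \textbf{104} (2010), 090501.

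\bibitem[M]{M} J. Milnor: On the concept of attractor, Comm. Math. Phys. \textbf{99} (1985), 177--195.

\bibitem[Mo]{Mo} C. Moore: Generalized shifts: unpredictability and undecidability in dynamical systems, Nonlinearity \textbf{4} (1991), 199--230.

\bibitem[MT]{MT} D. Mints, D. Turaev: High order tangencies, paratangencies, and universal dynamics, arXiv:2611.29561.

\bibitem[N]{N} S. Newhouse: Diffeomorphisms with infinitely many sinks, Topology \textbf{13} (1974), 9--18.

\bibitem[O]{O} A. Okunev: Milnor attractors of skew products with the fiber a circle, arXiv:1508.02132.

\bibitem[P]{P} J. Palis: A global view of dynamics and a conjecture on the denseness of finitude of attractors, Ast\'erisque \textbf{261} (2000), 335--347.

\bibitem[Sh]{Sh} I. Shilin: Locally topologically generic diffeomorphisms with Lyapunov unstable Milnor attractors, arXiv:1604.02437.

\bibitem[SZ]{SZ} P. D. Seymour, T. Zaslavsky: Averaging sets: a generalization of mean values and spherical designs, Adv. Math. \textbf{52} (1984), 213--240.

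\bibitem[VK]{VK} L. Viola, E. Knill: Robust dynamical decoupling of quantum systems with bounded controls, Phys. Rev. Lett. \textbf{90} (2003), 037901.

\end{thebibliography}
\end{document}
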